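\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\nf}{\mathsf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title{Closed negatively curved $5$-manifolds that fibre over the circle}
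\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed Riemannian $5$-manifolds of negative sectional curvature that fibre smoothly over the circle. They are branched covers of $X\times S^1$, where $X$ is a closed arithmetic hyperbolic $4$-manifold. The metric is constructed in all dimensions: every closed arithmetic hyperbolic manifold of simplest type and dimension at least three has a finite cover whose product with the circle has a branched cover with negative curvature operator.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

J{\o}rgensen~\cite{Jorgensen} found the first closed hyperbolic $3$-manifolds that fibre over the circle. Answering a question of Thurston~\cite{Thurston}, Agol~\cite{Agol08,Agol13} proved that every closed hyperbolic $3$-manifold has a finite cover of this kind. In this paper, to \emph{fibre} means to be the total space of a smooth fibre bundle over $S^1$, and to \emph{virtually fibre} means to have a finite cover that fibres.

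The Euler characteristic prevents hyperbolic manifolds of even dimension from fibring. In odd dimensions they are conjectured to fibre virtually~\cite[Conjecture~4.8]{Kielak25}. Italiano--Martelli--Migliorini~\cite{IMM} found a fibred hyperbolic $5$-manifold of finite volume, Martelli~\cite{Martelli} described an example with pseudo-Anosov monodromy, and Guo~\cite{Guo} found examples in dimension seven. All of these have cusps. The fillings of Fujiwara--Manning~\cite{FM} make them compact, but such a filling either contains a flat torus or fails to be a manifold. As far as we know, no closed Riemannian manifold of negative curvature and dimension greater than three has been shown to fibre, even if the curvature is allowed to vary.

The general theory does not produce one. Farrell's theorem~\cite{Farrell} needs dimension at least six, a finitely presented kernel, and homological finiteness over $\IZ$. The theorems of Kielak~\cite{Kielak20}, Fisher~\cite{Fisher} and Fisher--Italiano--Kielak~\cite{FIK} turn the vanishing of $L^2$-Betti numbers into homological finiteness over fields. Hughes--Leary--L\"uck~\cite{HLL} showed that a closed manifold can be $L^2$-acyclic over every field and still not virtually fibre. Avramidi--Okun--Schreve~\cite{AOS} constructed a closed aspherical $7$-manifold with hyperbolic fundamental group that does not virtually fibre.

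We prove two theorems.

\begin{itemize}
\item \emph{There are closed Riemannian $5$-manifolds of negative sectional curvature that fibre over the circle} (Theorem~\ref{the:main}). Their curvature operator is negative definite.

\item Let $X_0$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $n\ge3$. Then $X_0$ has a finite cover $X$ such that \emph{some branched cover $M$ of $X\times S^1$ has negative curvature operator} (Theorem~\ref{the:examples}). The projection $M\to S^1$ is a Morse--Bott map whose critical set is a disjoint union of hyperbolic $(n-1)$-manifolds.
\end{itemize}

The first theorem follows from the second. For $n=4$ the critical manifolds are hyperbolic $3$-manifolds. After passing to a finite cover they fibre compatibly, and a small perturbation of $M\to S^1$ has no critical points.

The main work is the construction of the metric. The branch locus consists of submanifolds $Y\times\{\mathrm{pt}\}$, with $Y\subset X$ a totally geodesic hypersurface. The excess cone angle along them has to be spread over all the flat planes of $X\times S^1$. To first order this is a system of linear inequalities on the graph that records how the sheets are joined. Branching also creates new flat planes, which are tangent to the hypersurfaces $Y$ and bounce between components of the branch locus. We overcome them by using a large number of hypersurfaces in general position, and by attaching these to the vertices of the graph at random.

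Several ingredients have a history. Smoothing a cone angle larger than $2\pi$ goes back to Gromov--Thurston~\cite{GT}, whose base manifold is already hyperbolic. Branched covers of products were used to destroy flats by Gromov~\cite{Gromov} and Brady~\cite{Brady}. The averaging in Lemma~\ref{lem:hypersurfaces} is a soft form of the equidistribution of Hecke points~\cite{COU}. The recursion in Lemma~\ref{lem:graph} is a variant of Lindley's recursion from queueing theory.

Our method does not give constant curvature or useful pinching bounds, and it gives fibrations only in dimension five. In particular the virtual fibring conjecture for hyperbolic manifolds remains open.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

\subsection{Two curvature computations}

Let $\mathcal R$ be the quadratic form on $\Lambda^2T$ given by the curvature tensor, normalised so that $\mathcal R(v\wedge w)$ is the sectional curvature when $v,w$ are orthonormal. A metric has \emph{negative curvature operator} if $\mathcal R$ is negative definite. This implies negative sectional curvature. Inequalities between symmetric tensors are inequalities of quadratic forms.

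\begin{lemma}\label{lem:first_order}
Let $(X,g)$ be hyperbolic. On an open subset of $X\times\IR$ consider a smooth function $u$ and a smooth section $A$ of $S^2T^*X$, also regarded as an endomorphism of $TX$. Suppose that
\[
P(A,u)=\partial_t^2A+\Hess_Xu
\]
is positive definite on a compact set $Z$. Then for all small $\eps>0$ the metric
\[
g_\eps=g(e^{2\eps A}\cdot,\cdot)+e^{2\eps u}dt^2
\]
has negative curvature operator on $Z$.
\end{lemma}

\begin{proof}
We have $g_\eps=g+dt^2+\eps h+O(\eps^2)$ with $h=2A+2u\,dt^2$. The field $\partial_t$ is parallel for the product metric. Hence for $v\in TX$ the first variation of $\mathcal R(v\wedge\partial_t)$ is
\[
-\tfrac12\bigl(\nabla^2_{t,t}h(v,v)+\nabla^2_{v,v}h(\partial_t,\partial_t)-2\nabla^2_{v,t}h(v,\partial_t)\bigr)=-P(A,u)(v,v).
\]
So in the splitting $\Lambda^2TX\oplus(TX\wedge\partial_t)$ the diagonal blocks of $\mathcal R$ are $-1+O(\eps)$ and $-\eps P(A,u)+O(\eps^2)$. The off-diagonal block is $O(\eps)$. Such a form is negative definite for small $\eps$.
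\end{proof}

Fix a smooth even function $\varsigma\colon\IR\to\IR$ with $\varsigma(t)=|t|$ for $|t|\ge1$ and $\varsigma''>0$ on $(-1,1)$. For $\ell>0$ put
\[
|t|_\ell=\ell\,\varsigma(t/\ell),\qquad \chi_\ell(t)=\tfrac12\partial_t^2|t|_\ell .
\]
The function $|t|_\ell$ is jointly convex and homogeneous of degree one in $(\ell,t)$. It satisfies $|t|_\ell\ge|t|$, with equality for $|t|\ge\ell$.

Let $(\Sigma,g_\Sigma)$ be a surface of negative curvature, and let $(Y,g_Y)$ be hyperbolic of dimension at least two. Call a smooth function $\Phi$ on an open subset of $\Sigma\times Y$ \emph{admissible} if
\[
|d_Y\Phi|\le\tfrac12\qquad\text{and}\qquad\Hess\Phi+\tfrac14g_Y>0 .
\]
Here the norm and the Hessian are those of the product metric $g_\Sigma+g_Y$.

\begin{lemma}\label{lem:twisted}
\begin{enumerate}
\item\label{it:tw1} If $\Phi$ is admissible, then $g_\Sigma+e^{2\Phi}g_Y$ has negative curvature operator.
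\item\label{it:tw2} If $\Phi_1$ and $\Phi_2$ are admissible, then so is the regularised maximum $\frac12(\Phi_1+\Phi_2+|\Phi_1-\Phi_2|_\ell)$ for every $\ell>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{it:tw1}) Put
\[
H=\Hess\Phi+(d_\Sigma\Phi)^2-(d_Y\Phi)^2+\tfrac12\bigl(1+|d_Y\Phi|^2+e^{2\Phi}|d_\Sigma\Phi|^2\bigr)g_Y .
\]
Then $H\ge\Hess\Phi+\frac14g_Y>0$. Choose an orthonormal frame for $g_\Sigma+e^{2\Phi}g_Y$, with vectors $e_a$ tangent to $\Sigma$ and $e_i$ tangent to $Y$. Let $\theta^a,\theta^i$ be the dual coframe. The mixed connection forms are $\theta^i_a=(e_a\Phi)\theta^i$. Differentiating gives the curvature forms $\Omega^i_a=H(e_a,\cdot)\wedge\theta^i$, while $\Omega^a_b$ is the curvature form of $\Sigma$. The remaining components come from the Gauss equation for the umbilic leaves $\{p\}\times Y$ and the formula for a conformal change of $g_Y$. Together these give
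\[
\mathcal R(\eta)=\sec(g_\Sigma)\,|\eta_\Sigma|^2-\sum_iH(\iota_{\theta^i}\eta,\iota_{\theta^i}\eta),
\]
where $\eta_\Sigma$ is the component of the bivector $\eta$ in $\Lambda^2T\Sigma$. This is negative for $\eta\ne0$.

(\ref{it:tw2}) At each point the differential is a convex combination of $d\Phi_1$ and $d\Phi_2$. The Hessian is the same combination of the two Hessians, plus a non-negative multiple of $(d\Phi_1-d\Phi_2)^2$.
\end{proof}

\subsection{Arithmetic manifolds of simplest type}\label{subsec:arith}

Let $\nf\subset\IR$ be a totally real number field with ring of integers $\mathcal O$. Let $q$ be a quadratic form on $\nf^{n+1}$ that has signature $(n,1)$ over $\IR$ and is definite at the other real places. Write $G=\SO_0(n,1)$ and $G_\nf=G\cap\SO(q,\nf)$. A hyperbolic $n$-manifold is \emph{arithmetic of simplest type} if its fundamental group is commensurable with $G\cap\SO(q,\mathcal O)$ for some such $q$. Closed examples exist for all $n$; take $q=x_1^2+\dots+x_n^2-\sqrt2x_0^2$.

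Let $\Gamma$ be the fundamental group of a closed example with $n\ge3$. We use the following facts.
\begin{itemize}
\item The group $G_\nf$ commensurates $\Gamma$. For each finite place $\mathfrak p$ it is dense in $G\times\SO(q,\nf_{\mathfrak p})$, by weak approximation~\cite[Chapter~7]{PR}.
\item If $v_0\in\nf^{n+1}$ and $q(v_0)>0$, then the hyperplane $v_0^\perp\subset\IH^n$ projects to a closed embedded two-sided hypersurface in some finite cover~\cite{Millson}.
\item The group $\Gamma$ is virtually special~\cite{BHW}, and hence virtually RFRS~\cite{Agol08}.
\end{itemize}

\subsection{Novikov rings and virtually fibring several \texorpdfstring{$3$}{3}-manifolds at once}

For a group $\Gamma$ and $\phi\in H^1(\Gamma;\IR)$, let $\widehat{\IQ\Gamma}{}^\phi$ be the Novikov ring. The following is contained in~\cite[Theorem~5.2]{Kielak20}.

\begin{theorem}[Kielak]\label{the:Kielak}
Let $\Gamma$ be an infinite finitely generated RFRS group. Let $C_*$ be a finite free $\IQ\Gamma$-chain complex whose $L^2$-Betti numbers all vanish. Then there are a subgroup $\Gamma'$ of finite index and a non-empty open set $U=-U\subseteq H^1(\Gamma';\IR)$ such that $\widehat{\IQ\Gamma'}{}^\phi\otimes_{\IQ\Gamma'}C_*$ is acyclic for every $\phi\in U$.
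\end{theorem}

We need the next consequence; compare~\cite[Theorem~5.3]{FIK}.

\begin{lemma}\label{lem:simultaneous}
Let $X$ be a closed arithmetic hyperbolic $4$-manifold of simplest type, and let $Y_1,\dots,Y_K\subset X$ be closed totally geodesic hypersurfaces. Then there are a finite cover $X'\to X$ and a class $\phi\in H^1(X';\IZ)$ with the following property. On each component $Y'$ of the preimage of each $Y_k$, the class $\phi$ is represented by a nowhere vanishing closed $1$-form.
\end{lemma}

\begin{proof}
We may assume that $\Gamma=\pi_1(X)$ is RFRS. Let $C_*$ be the direct sum of the rational cellular chain complexes of the preimages of the $Y_k$ in $\widetilde X$. It is a sum of complexes induced from closed hyperbolic $3$-manifolds, so its $L^2$-Betti numbers vanish~\cite{Dodziuk}. Take $\Gamma'=\pi_1(X')$ and $U$ from Theorem~\ref{the:Kielak}, and let $\phi$ be an integral positive multiple of a rational point of $U$.

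Let $\pi=\pi_1(Y')$. The complex $\IQ\Gamma'\otimes_{\IQ\pi}C_*(\widetilde{Y'};\IQ)$ is a direct summand of $C_*$. The $\IQ\pi$-module $\widehat{\IQ\pi}{}^{\pm\phi}$ is a direct summand of $\widehat{\IQ\Gamma'}{}^{\pm\phi}$. So the homology of $\pi$ with coefficients in $\widehat{\IQ\pi}{}^{\pm\phi}$ vanishes. Vanishing in degree zero gives $\phi|_\pi\neq0$. By Sikorav's theorem (see~\cite{Kielak20,Fisher} for rational coefficients), vanishing in degree one shows that $\ker(\phi|_\pi)$ is finitely generated. By Stallings' theorem~\cite{Stallings}, $\phi|_\pi$ is induced by a fibration.
\end{proof}

\subsection{The local lemma}

We use the Lov\'asz local lemma in the following form. It follows from~\cite[Lemma~5.1.1]{AlonSpencer} by taking the weights to be twice the probabilities.

\begin{lemma}\label{lem:LLL}
Consider finitely many independent random variables, and finitely many events, each determined by a set of at most $L$ of the variables. Suppose that for each variable the probabilities of the events involving it sum to at most $1/(4L)$. Then with positive probability none of the events occurs.
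\end{lemma}

\section{Branched covers built from graphs}\label{sec:construction}

Let $(X,g)$ be a closed connected hyperbolic manifold of dimension $n\ge3$. A \emph{dividing hypersurface} is a non-empty closed embedded totally geodesic hypersurface $Y$, not necessarily connected, together with a decomposition $X=X^+\cup X^-$. Here $X^+$ and $X^-$ are compact submanifolds with disjoint interiors and common boundary $Y$. On a collar $\{|\xi|<\rho\}$ of $Y$, where $\xi$ is the signed distance, we write
\[
g=d\xi^2+g^\top,\qquad g^\top=\cosh^2\xi\;g_Y .
\]
A function $f$ of $\xi$ has Hessian $f''d\xi^2+f'\tanh\xi\;g^\top$.

\begin{definition}[Switch graph]\label{def:switch}
A \emph{switch graph} over $X$ is a finite connected directed graph $\calg$ of girth at least three, with the following data. Each vertex $v$ has two incoming half-edges $e_1,e_2$ and two outgoing half-edges $e_1',e_2'$, and it is labelled by a dividing hypersurface $Y_v$, with sides $X_v^\pm$.

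A \emph{turn} at $v$ is a pair of distinct half-edges at $v$. We call
\begin{itemize}
\item the turns $\{e_1,e_1'\}$ and $\{e_2,e_2'\}$ \emph{open} at the points of $X_v^+$,
\item the turns $\{e_1,e_2'\}$ and $\{e_2,e_1'\}$ \emph{open} at the points of $X_v^-$, and
\item the turns $\{e_1,e_2\}$ and $\{e_1',e_2'\}$ \emph{open} at the points of $Y_v$.
\end{itemize}
Thus all six turns are open on $Y_v$, and exactly two are open elsewhere.
\end{definition}

Take a copy of $X\times[0,1]$ for each edge of $\calg$, so that each half-edge corresponds to a boundary copy of $X$. Identify the copies of a point $x\in X$ that belong to $e$ and $e'$ whenever the turn $\{e,e'\}$ is open at $x$. Call the resulting compact connected space $M(X,\calg)$. It comes with a map
\[
p\colon M(X,\calg)\to X\times\IR/\IZ .
\]

At the vertex $v$ the four copies of $Y_v$ become a single copy $W_v$. Put $W=\bigsqcup_vW_v$. Off $W$ the map $p$ is a local homeomorphism. Near $v$ we let $t$ be the lift of the circle coordinate that is negative on the incoming and positive on the outgoing half-edges. Normal to $W_v$, four half-discs are glued in the cyclic order $e_1,e_1',e_2,e_2'$. So $W_v$ has a neighbourhood with coordinates $(w,y)\in\IC\times Y_v$ in which
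\[
w^2=z=\xi+it .
\]
We write $r=|z|$. These charts make $M(X,\calg)$ a closed smooth $(n+1)$-manifold, and $p$ a smooth branched cover with local degree two along $W$. The closed $1$-form $dt$ vanishes exactly on $W$. Near $W$ it equals $d\operatorname{Im}(w^2)$.

Fix $\rho>0$ such that all the labels have embedded collars of width $\rho$. Fix a smooth function $f\colon[0,\infty)\to\IR$ with $f(s)=-s$ near $0$ that is constant on $[\rho/2,\infty)$. For a dividing hypersurface $Y$ define
\begin{equation}\label{eq:B}
B_Y=f''(|\xi|)\,d\xi^2+f'(|\xi|)\tanh|\xi|\;g^\top
\end{equation}
on the collar, and $B_Y=0$ elsewhere. This tensor field is continuous, vanishes on $Y$, and equals $\Hess f(|\xi|)$ off $Y$. The function $f(|\xi|)$ has a concave ridge along $Y$, and accordingly
\begin{equation}\label{eq:trace}
\int_X\tr B_Y=2\vol(Y)\int_0^\rho\bigl(f'(s)\cosh^{n-1}s\bigr)'\,ds=2\vol(Y)>0 .
\end{equation}
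We abbreviate $B_v=B_{Y_v}$.

\begin{definition}[Convex system]\label{def:convex}
Assign to each half-edge $e$ of $\calg$ a smooth symmetric $2$-tensor field $A_e$ on $X$. Let $\bar e$ be the other half of the edge containing $e$, and put $S_e=A_{\bar e}-A_e$. We call $(A_e)$ a \emph{convex system} if the following hold at each vertex $v$.
\begin{enumerate}
\item\label{it:cs1} If a turn $\{e,e'\}$ at $v$ is open at $x$, then at the point $x$
\[
A_e=A_{e'}\qquad\text{and}\qquad S_e+S_{e'}+B_v>0 .
\]
\item\label{it:cs2} On a neighbourhood of $Y_v$ there are functions $a_0$ and $s_e$ such that $A_e=a_0g$ and $S_e=s_eg$ for all four half-edges $e$ at $v$.
\end{enumerate}
\end{definition}

\section{Negative curvature from convex systems}\label{sec:curvature}

\begin{theorem}\label{the:criterion}
If $\calg$ admits a convex system, then $M=M(X,\calg)$ has a smooth Riemannian metric with negative curvature operator.
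\end{theorem}

\subsection{Preparation for the proof of Theorem~\ref{the:criterion}}

We construct a pair $(A,u)$ on $M\smallsetminus W$ to which Lemma~\ref{lem:first_order} applies, and which has a standard form near $W$.

The set of points at which a given turn is open is compact. So there is $\sigma>0$ such that $S_e+S_{e'}+B_v\ge10\sigma g$ wherever $\{e,e'\}$ is open. Recall that $B_v=0$ on $Y_v$. Hence for all small $\delta>0$ we have:
\begin{itemize}
\item $8\delta<\min\{\rho,1/2\}$, and $f(s)=-s$ on $[0,4\delta]$;
\item on $\{|\xi|\le4\delta\}$, Definition~\ref{def:convex}(\ref{it:cs2}) holds and $s_e+s_{e'}\ge9\sigma$ for all six turns.
\end{itemize}
In this subsection $C$ and $c_1$ denote positive constants independent of $\delta$. Fix a smooth function $\zeta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

Consider a vertex $v$. Choose a smooth function $\ell\colon X\smallsetminus Y_v\to(0,\delta]$ that equals $|\xi|$ where $|\xi|\le\delta/2$, and equals $\delta$ outside $\{|\xi|<\delta\}$. Define $f_\delta$ by
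\[
f_\delta(0)=0,\qquad f_\delta'(s)=\bigl(1-\zeta(2s/\delta)\bigr)f'(s).
\]
Then $f_\delta(|\xi|)$ extends to a smooth function on $X$. It vanishes where $|\xi|\le\delta/2$, and its Hessian is $B_v$ outside $\{|\xi|<\delta\}$.

Take a point of $M$ on a half-edge $e$ at $v$, with $|t|\le1/2$, lying over $x\notin Y_v$. Let $\{e,e'\}$ be the turn containing $e$ that is open at $x$. At this point put
\begin{equation}\label{eq:A0}
\begin{split}
A^0&=A_e+|t|(S_e-2\sigma g)+\tfrac12\bigl(|t|_\ell-|t|\bigr)(S_e+S_{e'}-4\sigma g)+\sigma\bigl(|t|_{8\delta}+t^2\bigr)g,\\
u^0&=\chi_\delta(t)\,f_\delta(|\xi|).
\end{split}
\end{equation}
These formulae define smooth fields on $M\smallsetminus W$, for three reasons.
\begin{itemize}
\item The terms of $A^0$ containing $|t|$ add up to $\frac12|t|(S_e-S_{e'})$, which is linear in $t$ across the turn.
\item The only term involving $e'$ vanishes near points with $\xi=0$ and $t\neq0$.
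\item For $|t|\ge8\delta$ we have $u^0=0$ and $A^0=A_e+|t|S_e-\sigma|t|(1-|t|)g$, so the definitions from the two ends of an edge agree.
\end{itemize}
Moreover
\begin{equation}\label{eq:P0}
P(A^0,u^0)=\chi_\ell\,(S_e+S_{e'}-4\sigma g)+\chi_\delta\Hess f_\delta(|\xi|)+2\sigma(\chi_{8\delta}+1)g .
\end{equation}
Outside the square $\{|\xi|<\delta,\ |t|<\delta\}$ this is at least $2\sigma g$. Indeed, either $\chi_\ell=\chi_\delta=0$, or $\ell=\delta$ and the Hessian is $B_v$.

We now modify the pair in the tube $\{r\le4\delta\}$ around $W_v$. There $A^0=a\,g$ for a function $a$ with
\[
|a|\le C,\qquad|\partial_ta|\le C,\qquad\partial_t^2a\ge2\sigma\chi_{8\delta}\ge c_1/\delta .
\]
We also have $\partial_\xi^2u^0=0$ for $r\ge2\delta$, and throughout the tube
\[
|\partial_\xi^2u^0|\le C\delta^{-2},\qquad|\partial_\xi u^0\cdot\tanh\xi|\le C .
\]
Let $\omega=\omega(r)$ be the function that vanishes for $r\ge4\delta$ and satisfies
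\[
-r\omega'(r)=\delta^{-2}\int_r^\infty s\,\zeta(s/2\delta)\,ds .
\]
Then $\omega\ge0$, $0\le-r\omega'\le8$, and $(\partial_\xi^2+\partial_t^2)\omega=\delta^{-2}\zeta(r/2\delta)$. For a constant $\Lambda>0$ put
\[
A=a\,g^\top+\bigl((1-\zeta(r/\delta))\,a+\Lambda\omega\bigr)d\xi^2,\qquad u=u^0+\Lambda\omega
\]
in the tubes, and $(A,u)=(A^0,u^0)$ elsewhere.

\begin{lemma}\label{lem:pair}
One can choose $\Lambda$ and $\delta$ such that $c_1/\delta\ge48\Lambda+1$ and $P(A,u)>0$ on $M\smallsetminus W$.
\end{lemma}

\begin{proof}
Only the tubes need checking. There $P(A,u)$ is a combination of $g^\top$ and $d\xi^2$. The coefficient of $g^\top$ is
\[
\partial_t^2a+(\partial_\xi u^0+\Lambda\partial_\xi\omega)\tanh\xi\ \ge\ c_1/\delta-C-8\Lambda .
\]
The coefficient of $d\xi^2$ is
\[
\partial_t^2\bigl((1-\zeta(r/\delta))a\bigr)+\partial_\xi^2u^0+\Lambda\delta^{-2}\zeta(r/2\delta).
\]
This is at least $(\Lambda-C)\delta^{-2}$ for $r\le2\delta$, and at least $\partial_t^2a>0$ for $r\ge2\delta$. Choose $\Lambda>C$, and then $\delta$ small.
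\end{proof}

\subsection{Proof of Theorem~\ref{the:criterion}}

Fix $\Lambda$ and $\delta$ as in Lemma~\ref{lem:pair}. From now on constants may depend on them, but not on $\eps$. By Lemma~\ref{lem:first_order}, for small $\eps$ the metric $g_\eps$ has negative curvature operator outside the tubes $\{r<\delta/4\}$.

It remains to treat the tube $\{r\le\delta/2\}$ around a single $W_v$. Write $Y=Y_v$. Let $\Sigma$ be the $w$-plane, with origin $o$. It is the union of four half-planes, indexed by the half-edges at $v$. On the tube, away from $W_v$, we have
\[
g_\eps=e^{2\lambda}|dz|^2+e^{2\Phi_{\mathrm{out}}}g_Y,\qquad\lambda=\eps\Lambda\omega,\qquad\Phi_{\mathrm{out}}=\log\cosh\xi+\eps a .
\]
The surface metric $e^{2\lambda}|dz|^2$ has negative curvature there, since $\lambda$ has positive Laplacian. By~\eqref{eq:A0} the function $a$ is Lipschitz. Let $a_o(y)$ be its value at $(o,y)$, which is smooth in $y$. Fix $C_1\ge1$ such that $|d_\Sigma a|\le C_1$ in the flat metric $|dz|^2$.

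\medskip\noindent\emph{Step 1: $\Phi_{\mathrm{out}}$ is admissible on $\{C_1\eps\le r\le\delta/2\}$.}
Here $\ell=|\xi|$. Use~\eqref{eq:A0} to compute the Hessian of $a$ with respect to $|dz|^2+g_Y$. It is the sum of three terms:
\begin{itemize}
\item $\frac12(s_e+s_{e'}-4\sigma)$ times the Hessian of $|t|_{|\xi|}$, which is non-negative;
\item $2\sigma(\chi_{8\delta}+1)\,dt^2$, which is at least $(c_1/\delta)\,dt^2$;
\item a bounded tensor whose $(\partial_t,\partial_t)$-entry vanishes, coming from the derivatives of $a_0$, $s_e$ and $s_{e'}$.
\end{itemize}
Replacing $|dz|^2$ by $e^{2\lambda}|dz|^2$ changes $\Hess\Phi_{\mathrm{out}}$ by a tensor on $T\Sigma$ of flat norm at most
\[
3\,|d\lambda|\,|d_\Sigma\Phi_{\mathrm{out}}|\le3\cdot\frac{8\Lambda\eps}{r}\,(r+C_1\eps)\le48\Lambda\eps .
\]
So $\Hess\Phi_{\mathrm{out}}+\frac14g_Y$ is bounded below by a form with diagonal blocks $\frac12d\xi^2$, $\frac18g_Y$ and $\eps\,dt^2$, and with off-diagonal blocks $O(\eps)$. This is positive definite for small $\eps$. Also $|d_Y\Phi_{\mathrm{out}}|=O(\eps)$.

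\medskip\noindent\emph{Step 2: smoothing the surface.}
Put $\mu(r)=-r\lambda'(r)$. On $(0,\delta]$ we have $\mu'<0$ and $\mu\le8\Lambda\eps<\frac12$. Modify $\mu$ on $[0,\eps]$ so that it becomes smooth on $[0,\delta]$, with $\mu(0)=\frac12$ and $\mu'<0$ on all of $[0,\delta]$. Redefine $\lambda$ on $(0,\eps)$ accordingly, and put $g_\Sigma=e^{2\lambda}|dz|^2$.

Now $\lambda+\frac12\log r$ is a smooth function of $r=|w|^2$ with positive derivative on $[0,\delta]$, and $g_\Sigma=4re^{2\lambda}|dw|^2$. So $g_\Sigma$ is smooth at $o$ and has negative curvature for $r\le\delta$. The same formula, with $\lambda=0$ for $r\ge4\delta$, makes the whole plane $\Sigma$ a complete simply connected surface of non-positive curvature.

Let $\dist$ and $\dist_0$ be the distance functions of $g_\Sigma$ and of the flat cone $|dz|^2$. We have $\lambda\ge0$ everywhere. For $r\ge\eps$ we have $\lambda\le\lambda(\eps)$, and $\lambda(\eps)\to0$ as $\eps\to0$. The disc $\{r\le\eps\}$ has $g_\Sigma$-radius at most $2\eps e^{\lambda(\eps)}$, because $\mu\le\frac12$. Hence
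\begin{equation}\label{eq:dist}
\dist_0\le\dist\le(1+o(1))\dist_0+5\eps\qquad(\eps\to0).
\end{equation}

\medskip\noindent\emph{Step 3: an admissible function near $W_v$.}
On $Y$ consider the four functions $\max\{4\sigma-s_e,0\}$. Since $s_e+s_{e'}\ge9\sigma$, at most one of them is non-zero at each point. Let $\alpha_e\ge0$ be smooth functions on $Y$ that approximate them within $\sigma/8$. Then for each $e$
\begin{equation}\label{eq:alpha}
\sum_{e'\neq e}\alpha_{e'}-\alpha_e\le s_e-\tfrac72\sigma\qquad\text{on }Y .
\end{equation}

Let $C_2$ and $R>2C_1$ be constants to be chosen. Let $p_e$ be the point with $\xi=0$ and $|t|=2R\eps$ in the half-plane $e$. On the disc $\{r\le(R+1)\eps\}$ define
\[
b_e=\dist(\cdot,p_e)-2R\eps,\qquad b_o=\sqrt{\dist(\cdot,o)^2+\eps^2},
\]
\[
\Phi_{\mathrm{in}}=\eps\Bigl(a_o+\sum_e\alpha_eb_e+\sigma b_o+C_2\eps\Bigr).
\]
The functions $b_e$ and $b_o$ are smooth, convex and $1$-Lipschitz. Hessian comparison gives $\Hess b_o\ge\eps^2b_o^{-3}g_\Sigma$. So the restriction of $\Hess\Phi_{\mathrm{in}}$ to $T\Sigma$ is bounded below by a positive multiple of $g_\Sigma$, independently of $\eps$. Its other entries are $O(\eps)$, and so is $d_Y\Phi_{\mathrm{in}}$. Thus $\Phi_{\mathrm{in}}$ is admissible for small $\eps$.

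\medskip\noindent\emph{Step 4: gluing.}
In this step $C$ is independent of $\eps$, $R$ and $C_2$, and $\eps$ is small in terms of $R$. By~\eqref{eq:dist} we have $b_e\ge-r$. So on $\{r\le2C_1\eps\}$
\[
\Phi_{\mathrm{in}}-\Phi_{\mathrm{out}}\ge(C_2-C)\eps^2 .
\]
Fix $C_2$ so that the right-hand side is at least $\eps^2$.

On the half-plane $e$, \eqref{eq:dist} also gives
\[
b_e\le|\xi|-|t|+6\eps,\qquad b_{e'}\le|\xi|+|t|+6\eps\quad(e'\neq e),\qquad b_o\le|\xi|+|t|+7\eps .
\]
On the same half-plane, \eqref{eq:A0} gives $a-a_o\ge(s_e|_Y-2\sigma)|t|-C|\xi|$. Together with~\eqref{eq:alpha} we obtain
\[
\frac{\Phi_{\mathrm{out}}-\Phi_{\mathrm{in}}}{\eps^2}\ \ge\ \frac13\Bigl(\frac\xi\eps\Bigr)^2-C\,\frac{|\xi|}\eps+\frac\sigma2\,\frac{|t|}\eps-C-C_2 .
\]
Fix $R$ so large that the right-hand side is at least $1$ whenever $r\ge R\eps$.

On $\{C_1\eps\le r\le(R+1)\eps\}$ let $\Phi$ be the regularised maximum of $\Phi_{\mathrm{in}}$ and $\Phi_{\mathrm{out}}$ with $\ell=\eps^2$. It equals $\Phi_{\mathrm{in}}$ for $r\le2C_1\eps$ and $\Phi_{\mathrm{out}}$ for $r\ge R\eps$. It therefore extends to a smooth function on the whole tube, which is admissible by Lemma~\ref{lem:twisted}(\ref{it:tw2}). By Lemma~\ref{lem:twisted}(\ref{it:tw1}) the smooth metric $g_\Sigma+e^{2\Phi}g_Y$ has negative curvature operator. It agrees with $g_\eps$ for $r\ge R\eps$. Doing this at every vertex proves Theorem~\ref{the:criterion}.\qed

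\section{Negatively curved examples in all dimensions}\label{sec:examples}

\begin{theorem}\label{the:examples}
Let $X_0$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $n\ge3$. Then there are a finite cover $X\to X_0$ and a switch graph $\calg$ over $X$ that admits a convex system. In particular the branched cover $M(X,\calg)$ of $X\times S^1$ has a smooth Riemannian metric with negative curvature operator.
\end{theorem}

\subsection{Preparation for the proof of Theorem~\ref{the:examples}}

We need three lemmas. They concern, in turn, hypersurfaces, convex functions on graphs, and the choice of labels.

\begin{lemma}\label{lem:hypersurfaces}
There are constants $\rho,b,c>0$ and $m\ge1$, and a function $f$ as in Section~\ref{sec:construction}, with the following property. For arbitrarily large $K$ there are a finite cover $X\to X_0$ and a list $Y_1,\dots,Y_K$ of dividing hypersurfaces in $X$, with embedded collars of width $\rho$, such that:
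\begin{enumerate}
\item\label{it:h1} $-bg\le B_{Y_k}\le bg$ for all $k$;
\item\label{it:h2} $\frac1K\sum_kB_{Y_k}\ge2cg$;
\item\label{it:h3} each point of $X$ lies in $Y_k$ for at most $m$ indices $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the notation of Subsection~\ref{subsec:arith}. Fix $v_0\in\nf^{n+1}$ with $q(v_0)>0$, and a finite place $\mathfrak p$ at which $q$ is isotropic. Choose a hyperbolic pair of isotropic vectors $v_+,v_-\in\nf_{\mathfrak p}^{n+1}$ with $\langle v_0,v_-\rangle\neq0$. Let $\mathcal U\le\SO(q,\nf_{\mathfrak p})$ be a compact open subgroup so small that $\mathcal Uv_0$ misses $v_-^\perp$. The group $\Gamma^*=G_\nf\cap\mathcal U$ is dense in $G$, and it meets $\pi_1(X_0)$ in a subgroup of finite index.

Choose a subgroup of finite index in $\Gamma^*\cap\pi_1(X_0)$ for which $v_0^\perp$ projects to an embedded two-sided hypersurface. If this hypersurface does not separate, pass to the dual double cover and take its preimage. We obtain a lattice $\Gamma\le\Gamma^*\cap\pi_1(X_0)$ and a dividing hypersurface in $\Gamma\backslash\IH^n$. Its preimage $\widetilde Y\subset\IH^n$ is a union of hyperplanes with normal vectors in $\Gamma^*v_0$. Choose $\rho$ and $f$ for this hypersurface. Let $B$ be the lift of the tensor~\eqref{eq:B} to $\IH^n$, and let $b$ bound its norm.

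\smallskip\noindent\emph{Averaging.}
Fix a unit tangent vector $\nu$ of $\IH^n$, and define $\beta\colon G\to\IR$ by $\beta(h)=B(h\nu,h\nu)$. This function is continuous and left $\Gamma$-invariant. By~\eqref{eq:trace} its mean $\bar\beta$ is positive.

Consider the left $\Gamma$-invariant functions that are averages of finitely many translates $\beta(\gamma\,\cdot)$ with $\gamma\in\Gamma^*$. Let $\mathcal C$ be their uniform closure. All members of $\mathcal C$ have mean $\bar\beta$. They have a common bound and a common modulus of continuity under right translation. So $\mathcal C$ is a compact convex set of functions on $\Gamma\backslash G$. For $\gamma\in\Gamma^*$ it is preserved by the Hecke operator $T_\gamma$, where $T_\gamma\beta'(h)$ is the average of $\beta'(\gamma\gamma'h)$ over $\gamma'\in(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash\Gamma$.

Choose $\beta_\infty\in\mathcal C$ with the largest possible minimum, and suppose that it is not constant. Since $\Gamma^*$ is dense, finitely many $\gamma_i\in\Gamma^*$ suffice to move every point of a compact fundamental set into the open set $\{\beta_\infty>\min\beta_\infty\}$. The average of the functions $T_{\gamma_i}\beta_\infty$ then has a larger minimum, a contradiction. So $\beta_\infty$ is the constant $\bar\beta$. Put $c=\bar\beta/4$. It follows that there are $\gamma_1,\dots,\gamma_J\in\Gamma^*$ with
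\begin{equation}\label{eq:average}
\frac1J\sum_{j=1}^J(\gamma_j)_*B\ge2cg\qquad\text{on }\IH^n .
\end{equation}

\smallskip\noindent\emph{General position.}
Let $N\ge1$. The isotropic vectors in $\nf_{\mathfrak p}^{n+1}$ do not lie in a finite union of hyperplanes. So there are $N$ isotropic lines, any $n+1$ of which are linearly independent. Choose neighbourhoods $U_1,\dots,U_N$ of these lines in projective space such that this independence holds for all choices of one point from each $U_i$.

Let $\tau\in\SO(q,\nf_{\mathfrak p})$ expand $v_+$, contract $v_-$, and fix their orthogonal complement. The powers of $\tau$ move the compact set $[\mathcal Uv_0]$ uniformly towards $[v_+]$. The group $\SO(q,\nf_{\mathfrak p})$ is transitive on isotropic lines. By weak approximation there are therefore $h_1,\dots,h_N\in G_\nf$ with $h_i[\mathcal Uv_0]\subset U_i$.

Consider the $K=NJ$ families of hyperplanes $h_i\gamma_j\widetilde Y$. Any $n+1$ of these hyperplanes with distinct indices $i$ have normal vectors that are independent over $\nf_{\mathfrak p}$. They are then independent over $\nf$ and over $\IR$, so the hyperplanes have no common point. Hence each point lies on at most $m=nJ$ of the families.

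Let $X$ be the quotient of $\IH^n$ by the intersection of $\Gamma$ with its conjugates by all the $h_i\gamma_j$. The families descend to dividing hypersurfaces in $X$ that satisfy (\ref{it:h1}) and (\ref{it:h3}). Assertion (\ref{it:h2}) follows from~\eqref{eq:average}.
\end{proof}

\begin{lemma}\label{lem:graph}
Let $Q,D,L$ be positive integers with $L\ge10QD^{3/2}$. Consider a finite simple graph whose vertices have valence at least two and are divided into good and bad ones. Suppose that every good vertex has valence two, and that every non-backtracking path with $L$ vertices visits bad vertices at most $D$ times. Then there is a function $a$ on the vertices such that, for any two distinct neighbours $v',v''$ of a vertex $v$,
\[
a(v')+a(v'')-2a(v)\ \ge\ \begin{cases}-1&\text{if $v$ is good,}\\ Q&\text{if $v$ is bad.}\end{cases}
\]
\end{lemma}

\begin{proof}
For a non-backtracking path $(v_0,\dots,v_l)$ define integers $p_0,\dots,p_{l+1}$ by $p_0=0$ and
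\[
p_{i+1}=\begin{cases}p_i-1&\text{if $v_i$ is good,}\\ \max\{p_i,0\}+Q&\text{if $v_i$ is bad.}\end{cases}
\]
Define the \emph{value} of the path to be $p_0+\dots+p_l$. We claim that the values are bounded above.

Give good vertices weight $-1$ and bad vertices weight $Q$. Any $L$ consecutive vertices have non-positive total weight. So any string of consecutive vertices has total weight at most $QD$. Now $p_i$ is at most the total weight of $v_j,\dots,v_{i-1}$, where $j\le i$ is the last index with $p_j\le0$. Hence $p_i\le QD$ for all $i$.

Consider a block of $L$ consecutive indices. The number $\max\{p_i,0\}$ starts at a value at most $QD$. It increases by $Q$ at each bad vertex, and it drops by one at each good vertex where it is positive. So there are at most $3QD$ indices at which $v_i$ is bad or $p_i>0$. These contribute at most $3Q^2D^2$ to $\sum p_i$.

There remain $l'\ge L/2\ge5D$ indices. They form at most $2D$ intervals, and on each interval $p_i$ is non-positive and decreases by one at each step. By the Cauchy--Schwarz inequality they contribute at most
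\[
-\frac12\Bigl(\frac{l'^2}{2D}-l'\Bigr)\le-\frac{3l'^2}{20D}\le-\frac{3L^2}{80D}<-3Q^2D^2 .
\]
So each block has negative sum, and every value is at most $LQD$. This proves the claim.

Let $a(v)$ be the largest value of a path ending at $v$. The trivial path shows that $a\ge0$. Suppose that the maximum at $v$ is attained by $(v_0,\dots,v_l)$ with $l\ge1$. Shortening and extending this path gives
\[
a(v_{l-1})\ge a(v)-p_l,\qquad a(v')\ge a(v)+p_{l+1}\quad\text{for all other neighbours }v' .
\]
If $v$ is good, then $p_{l+1}-p_l=-1$. If $v$ is bad, then $p_{l+1}-p_l\ge Q$ and $2p_{l+1}\ge Q$. In both cases the required inequalities follow. Finally suppose that the maximum is attained by the trivial path, so that $a(v)=0$. Then $a\ge0$ at all neighbours of $v$, and $a\ge Q$ at them if $v$ is bad.
\end{proof}

Take $X$ and $Y_1,\dots,Y_K$ from Lemma~\ref{lem:hypersurfaces}, with $K$ large, and put
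\[
T=\lceil(\log K)^2\rceil,\qquad L=\lceil K^{5/3}\rceil .
\]
Since free groups are residually finite, the directed rose with two petals has a finite connected cover $\calg$ of girth greater than $L+1$. Number the two incoming and the two outgoing half-edges at each vertex. Any labelling of the vertices by $1,\dots,K$ now makes $\calg$ a switch graph.

For $x\in X$ let $\calg_x$ be the graph obtained from $\calg$ by splitting each vertex $v$ with $x\notin Y_v$ into two vertices of valence two, one for each turn open at $x$. The vertices with $x\in Y_v$ keep valence four. Non-backtracking paths in $\calg_x$ correspond to paths in $\calg$ all of whose turns are open at $x$. For a vertex $p$ of $\calg_x$ lying over $v$, write $B_p=B_v(x)$. A \emph{window} is a string of $2T+1$ consecutive vertices on a non-backtracking path. It is \emph{weak} if the mean of the $B_p$ over it is not $\ge cg$.

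\begin{lemma}\label{lem:labels}
For all sufficiently large $K$ there is a labelling with the following property. For every $x\in X$, every non-backtracking path with $L$ vertices in $\calg_x$ contains fewer than $K$ vertices of valence four, and fewer than $K$ disjoint weak windows.
\end{lemma}

\begin{proof}
We first reduce to finitely many points $x$. Partition the symmetric $n\times n$ matrices of norm at most $b$ into $n_0$ classes of diameter at most $c/2$. The number $n_0$ is independent of $K$. Choose an orthonormal frame at each $x$. The \emph{type} of $x$ records two things for each $k$: the class of $B_{Y_k}(x)$, and whether $x$ lies on $Y_k$, on its positive side or on its negative side. There are at most $(3n_0)^K$ types. Choose one representative point of each type that occurs.

Let $x$ be a representative. Call a sequence $(k_1,\dots,k_L)$ of labels \emph{faulty} for $x$ if at least one of the following holds.
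\begin{itemize}
\item We have $x\in Y_{k_i}$ for at least $K$ indices $i$.
\item There are $K$ disjoint intervals of $2T+1$ indices on which the mean of $B_{Y_{k_i}}(x)$ is not $\ge\frac32cg$.
\end{itemize}
Suppose that the $k_i$ are independent and uniformly distributed. Then $x\in Y_{k_i}$ with probability at most $m/K$. By Lemma~\ref{lem:hypersurfaces}(\ref{it:h1}) and~(\ref{it:h2}), and Hoeffding's inequality applied to each matrix entry, a given interval fails with probability at most $2n^2e^{-c'T}$. Here $c'>0$ is independent of $K$, so this is also at most $m/K$ when $K$ is large. Hence
\[
\mathbb P(\text{faulty})\le2\binom LK\Bigl(\frac mK\Bigr)^K\le2\bigl(6mK^{-1/3}\bigr)^K .
\]
Let $Z$ be the number of indices $i$ with $x\in Y_{k_i}$. Then $\mathbb E\,9^Z\le(1+8m/K)^L\le\exp(16mK^{2/3})$. By the Cauchy--Schwarz inequality
\begin{equation}\label{eq:faulty}
\mathbb E\bigl[3^Z\,1_{\text{faulty}}\bigr]\le2\exp(8mK^{2/3})\bigl(6mK^{-1/3}\bigr)^{K/2}.
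\end{equation}

Now label the vertices of $\calg$ independently and uniformly. Consider a representative $x$ and a non-backtracking edge path $\gamma$ in $\calg$ with $L$ interior vertices. These vertices are distinct, by the choice of girth. Let $\mathcal E_{x,\gamma}$ be the event that all $L$ turns of $\gamma$ are open at $x$ and the sequence of labels along $\gamma$ is faulty for $x$. This event is determined by $L$ of the variables.

Fix $x$, a vertex $v$, a position $j$, and a sequence $(k_1,\dots,k_L)$. We count the paths $\gamma$ with $j$-th interior vertex $v$ whose turns would all be open at $x$ if $\gamma$ carried these labels. There are four choices for the half-edge through which $\gamma$ enters $v$. The path is then extended in both directions. At a label with $x\in Y_{k_i}$ there are three ways to continue, and at any other label there is one. So there are at most $4\cdot3^Z$ such paths. Each carries the given labels with probability $K^{-L}$.

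Summing over sequences, positions and representatives, the events involving $v$ have total probability at most $4L(3n_0)^K$ times the right-hand side of~\eqref{eq:faulty}. The factor $K^{-K/6}$ makes this less than $1/(4L)$ for large $K$. By Lemma~\ref{lem:LLL} some labelling avoids all the events.

An arbitrary point $x$ has the same open turns as the representative of its type. A window that is weak for $x$ has mean not $\ge\frac32cg$ at the representative. So this labelling has the required property.
\end{proof}

\subsection{Proof of Theorem~\ref{the:examples}}

Fix an integer $Q>4b/c$, and put $D=20KT$. Take $K$ so large that Lemma~\ref{lem:labels} applies and $L\ge10QD^{3/2}$. Fix a labelling as in that lemma. We first solve the conditions of Definition~\ref{def:convex} at a single point $x\in X$.

Call a vertex of $\calg_x$ \emph{good} if its distance from every vertex of valence four exceeds $2T+1$ and the window centred at it is not weak. Call it \emph{bad} otherwise. Consider a non-backtracking path with $L$ vertices, and a bad vertex on it. This vertex lies within $2T+1$ steps of an end of the path, or within $2T+1$ steps of a vertex of valence four on the path, or it is the centre of a weak window in the path. In the last case its window meets a member of any maximal family of disjoint weak windows. So by Lemma~\ref{lem:labels} the path contains at most
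\[
(4T+3)(K+2)+(4T+1)K\le D
\]
bad vertices. Let $a$ be the function on the vertices of $\calg_x$ given by Lemma~\ref{lem:graph}.

Next we average the tensors $B_p$ along the graph. For $j\in\IZ$ put
\[
\varphi(j)=\frac{(T-|j|)(T-|j|+1)}{2(2T+1)}\quad\text{if }|j|\le T,\qquad\varphi(j)=0\quad\text{otherwise}.
\]
The second difference of $\varphi$ is $\frac1{2T+1}1_{[-T,T]}-1_{\{0\}}$. For a vertex $p$ of $\calg_x$ define
\[
E(p)=\sum_q\varphi\bigl(\dist(p,q)\bigr)B_q ,
\]
where $q$ runs over the vertices whose distance from every vertex of valence four exceeds $T+1$. Then $E$ vanishes at the vertices of valence four and at their neighbours.

Let $p',p''$ be distinct neighbours of $p$, and consider $E(p')+E(p'')-2E(p)+B_p$. If $p$ is good, this is the mean of the $B_q$ over the window centred at $p$, so it is at least $cg$. In all cases it is at least $-2bg$. Hence $A(p)=E(p)+\frac c2a(p)g$ satisfies
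\begin{equation}\label{eq:pointwise}
A(p')+A(p'')-2A(p)+B_p>0
\end{equation}
for all such $p,p',p''$.

Extend each $E(p)$ to a smooth tensor field near $x$, extending zero by zero, and keep each $a(p)$ constant. For a half-edge $e$ attached to $p$ in $\calg_x$, put $A^x_e=A(p)$. Choose a connected neighbourhood $U_x$ of $x$ that misses every $Y_k$ not containing $x$, and on which the strict inequalities~\eqref{eq:pointwise} persist.

A turn that is open at some point of $U_x$ is open at $x$. So the fields $A^x_e$ satisfy Definition~\ref{def:convex}(\ref{it:cs1}) on $U_x$. If $Y_v$ meets $U_x$, then $v$ has valence four in $\calg_x$. In that case the four fields $A^x_e$ at $v$ coincide on $U_x$, and they and the fields $A^x_{\bar e}$ are multiples of $g$.

Finally, choose a finite smooth partition of unity $(\vartheta_i)$ with compact supports in sets $U_{x_i}$, and put
\[
A_e=\sum_i\vartheta_iA_e^{x_i}.
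\]
Condition~(\ref{it:cs1}) is pointwise and convex, so it holds on all of $X$. A small neighbourhood of $Y_v$ meets only those supports that meet $Y_v$, so condition~(\ref{it:cs2}) holds as well. Thus $(A_e)$ is a convex system, and Theorem~\ref{the:criterion} completes the proof.\qed

\section{Fibring in dimension five}\label{sec:fibring}

\begin{theorem}\label{the:main}
Let $X_0$ be a closed arithmetic hyperbolic $4$-manifold of simplest type. Then there are a finite cover $X'\to X_0$ and a closed connected smooth $5$-manifold $M'$ with the following properties:
\begin{enumerate}
\item\label{it:m1} $M'$ is a branched cover of $X'\times S^1$;
\item\label{it:m2} $M'$ has a smooth Riemannian metric with negative curvature operator, and in particular with negative sectional curvature;
\item\label{it:m3} $M'$ is the total space of a smooth fibre bundle over $S^1$.
\end{enumerate}
\end{theorem}

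\begin{proof}
Take $X$ and $\calg$ from Theorem~\ref{the:examples}. Apply Lemma~\ref{lem:simultaneous} to the labels of $\calg$ to obtain $X'\to X$ and $\phi\in H^1(X';\IZ)$. Replace each label by its preimage in $X'$, and put $M'=M(X',\calg)$. This gives (\ref{it:m1}). The manifold $M'$ is the pullback of the cover $X'\to X$ under $M(X,\calg)\to X$. It is therefore a finite cover of $M(X,\calg)$, which gives (\ref{it:m2}).

Let $\theta$ be a closed $1$-form on $M'$ representing the pullback of $\phi$. The components $Y'$ of the branch locus $W\subset M'$ have pairwise disjoint tubular neighbourhoods $D^2\times Y'$. On each $Y'$ the class of $\theta$ contains a nowhere vanishing closed form $\theta_{Y'}$. After adding an exact form we may assume that, near each $Y'$, the form $\theta$ is the pullback of $\theta_{Y'}$ under $D^2\times Y'\to Y'$.

Consider $dt+s\theta$ for a small rational number $s>0$. Near $W$ the form $dt=d\operatorname{Im}(w^2)$ vanishes on $TY'$. So $dt+s\theta$ restricts to $s\theta_{Y'}$ on each $\{w\}\times Y'$, and it has no zeros there. On the compact complement of a neighbourhood of $W$ the form $dt$ has no zeros, so neither does $dt+s\theta$ when $s$ is small. Thus $dt+s\theta$ is a nowhere vanishing closed $1$-form with rational periods. Integrating a suitable multiple of it gives a submersion $M'\to S^1$. By Ehresmann's theorem this is a smooth fibre bundle, which proves (\ref{it:m3}).
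\end{proof}

\begin{remark}
The assumption $n=4$ is used only in Lemma~\ref{lem:simultaneous}. If the conclusion of that lemma holds for some even $n\ge6$, then the same proof gives closed negatively curved $(n+1)$-manifolds that fibre. This would require closed hyperbolic $(n-1)$-manifolds that fibre, and we know of none.
\end{remark}

\begin{question}\
\begin{enumerate}
\item Is there a closed Riemannian manifold of negative sectional curvature that fibres over the circle in every odd dimension at least seven?
\item Given $\eps>0$, is there a closed Riemannian $5$-manifold with sectional curvatures in $[-1-\eps,-1]$ that fibres over the circle?
\end{enumerate}
\end{question}

\end{document}
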